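# A sharp product-set inequality for cost, and fixed price one without a cost hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be generated by a finite set $S\ni e$. We prove that every free probability measure preserving action of $\Gamma$ satisfies
$$\operatorname{Cost}-1\le \frac{|ASB|-|A|-|B|}{|A||B|}$$
for all nonempty finite $A,B\subseteq\Gamma$. Equality is attained in free groups and in finite groups. From a version with several sets we deduce that every countable group with a limit-amenable, partially doubly recurrent action has fixed price one. This removes the normalized-cost hypothesis from the main theorem of Bevilacqua and Bowen. The inequality also strictly extends Slutsky's criterion for fixed price one, and it gives the optimal constant in the Razborov–Safin theorem.

## 1. Introduction

A countable group has *fixed price one* if all its essentially free probability measure preserving (pmp) actions have cost one. A recent preprint [OAI] constructs a group with free actions of different costs, so a bound for one action need not hold for all of them.

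### Previous results

Building on Frączyk, Mellick and Wilkens [FMW], Bevilacqua and Bowen proved the following [BB, Theorem 1.3]. If $\Gamma$ has an infinite measure preserving action that is limit-amenable, partially doubly recurrent, and of normalized cost $p$, then every free pmp action of $\Gamma$ has cost at most $p$. To get fixed price one they must show separately that $p=1$. They do so for exact groups and for direct products satisfying a growth condition.

Khezeli [Kh] proved that every product of two infinite countable groups has fixed price one.

The strongest criterion of this kind that I know is Slutsky's [Sl, Theorem 1.1]. An infinite group with a finite symmetric generating set $S\ni e$ has fixed price one if
$$\inf_F\frac{|FSF^{-1}|}{|F|^2}=0, \tag{1}$$
where $F$ ranges over nonempty finite sets. Together with its locally compact version, this covers products, higher-rank lattices and lattices in affine buildings. Writing $\alpha=|FSF^{-1}|/|F|^2$, his proof gives
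$$\operatorname{Cost}-1\le t^2\alpha+|S|(1+2t)e^{-t}\qquad(0<t<|F|). \tag{2}$$

### New results

First, the normalized cost in the Bevilacqua–Bowen theorem is irrelevant.

**Theorem A.** *A countable group with a limit-amenable, partially doubly recurrent, infinite measure preserving action has fixed price one.*

The action need not be free or ergodic, and the group need not be exact or finitely generated. The proof rests on the following inequality and its extension to several sets.

**Theorem B.** *Let $\Gamma$ be generated by a finite set $S\ni e$, not necessarily symmetric. For every free pmp action of $\Gamma$ and all nonempty finite $A,B\subseteq\Gamma$,*
$$|ASB|\ \ge\ |A|+|B|+(\operatorname{Cost}-1)\,|A||B|. \tag{3}$$

Thus (2) improves to $\operatorname{Cost}-1\le\alpha-2/|F|$, with no logarithmic loss and no dependence on $|S|$. Equality holds in (3) for arbitrarily large sets in every free group of finite rank.

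**Theorem C.** *Fix a free pmp action of a countable group $\Gamma$. Let $A_1,\dots,A_m\subseteq\Gamma$ be nonempty finite sets, and let $S_{ij}\subseteq\Gamma$, for $i<j$, be finite and possibly empty. Suppose that for each $j\ge2$ there is $i<j$ with $e\in S_{ij}$. Then there is a finitely generated subgroup $\Lambda$, containing every $S_{ij}$, whose orbit relation $R_\Lambda$ satisfies*
$$\operatorname{Cost}(R_\Lambda)-1\ \le\ \sum_{i<j}\frac{|A_iS_{ij}A_j^{-1}|}{|A_i||A_j|}-\sum_i\frac1{|A_i|}.$$

Even as a qualitative criterion, Theorem B applies to strictly more groups than (1).

**Proposition D.** *There is a finitely presented group with $\inf_{A,B}|ASB|/(|A||B|)=0$ for some finite generating set $S\ni e$, but for which (1) fails for every finite generating set.*

Read in the other direction, (3) constrains every group that has an action of cost greater than one.

**Corollary E.** *Suppose that a finitely generated group $\Gamma$ has a free pmp action of cost at least $1+\kappa$, with $\kappa>0$. Let $S\ni e$ be any finite generating set, and put $\omega=\lim|S^n|^{1/n}$. Then:*

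1. *$1+\kappa|S^{2k-1}|\ge(1+\kappa|S|)^k$ for all $k\ge1$.*
2. *$\omega^n\le|S^n|\le(\omega^{n+1}-1)/\kappa$ for all $n\ge0$.*
3. *If $S$ is symmetric and $N$ is an infinite normal subgroup, then the growth rate of $\Gamma/N$ with respect to $S$ is less than $\omega$. That is, $\Gamma$ is growth tight.*

One may take $\kappa=\beta_1^{(2)}(\Gamma)$ whenever this is positive. For symmetric $S$, part 2 with an unspecified constant can also be derived from Slutsky's criterion. The upper bound stated here is attained in free groups. Growth tightness was recently proved for acylindrically hyperbolic groups [DY]. Part 3 covers groups outside that class, such as the torsion groups with $\beta_1^{(2)}>0$ of [LO].

Finally, let $U$ be a finite subset of a free group, not contained in a cyclic subgroup. Razborov [R] proved $|U^3|\ge|U|^2/(\log|U|)^{O(1)}$. Safin [Sa] proved $|U^3|\ge c|U|^2$, and Button [Bu] obtained $c=1/7776$ in a wider class of groups.

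**Corollary F.** *For such $U$ we have $|U^3|\ge|U|^2+2|U|$. The leading constant $1$ is optimal.*

### Method

As in [Kh, Sl], we cover the orbits by translates of a finite set. Those papers place the translates at random and pay for their overlaps. We first pass to a subset minimizing a suitable ratio, an idea taken from Petridis's proof of the Plünnecke inequalities [P]. We then add translates one at a time and track a potential, for which the overlaps cause no loss. An earlier link between cost and isoperimetry is in [LPV]. Only countable groups are treated here.

## 2. Preliminaries

Groups act on the right. Fix a free pmp action of $\Gamma$ on a standard probability space $(\Omega,\mu)$. After discarding a null set, it is free everywhere. The cost of a subrelation of the orbit relation is the infimum of $\sum_i\mu(\operatorname{dom}\varphi_i)$ over countable families of Borel partial bijections $\varphi_i$ generating it. For $\Lambda\le\Gamma$ put
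$$\delta(\Lambda)=\operatorname{Cost}(R_\Lambda)-1.$$
This is finite when $\Lambda$ is finitely generated. We write $|T\Lambda/\Lambda|$ and $|\Lambda\backslash\Lambda T|$ for the numbers of left and right cosets meeting $T$. Thus $|T\Lambda/\Lambda|=|\Lambda\backslash\Lambda T^{-1}|$.

We use the following standard facts; see [G1, G2, KM] for the first three and [KST] for the last.

- If $\Lambda$ is infinite, then $\delta(\Lambda)\ge\beta_1^{(2)}(\Lambda)\ge0$. If it is infinite and amenable, then $\delta(\Lambda)=0$.
- We have $\delta=-1/|\Lambda|$ for a finite group $\Lambda$, and $\delta=r-1$ for a free group of rank $r$. For an amalgam $A*_CB$ of finite groups, $\delta=1/|C|-1/|A|-1/|B|$.
- If $Y$ is a complete section of $R$, meaning that it meets almost every class, then $\operatorname{Cost}(R|_Y)=\operatorname{Cost}(R)-1+\mu(Y)$. Here $\mu|_Y$ is not normalized. A relation with infinite classes has complete sections of arbitrarily small measure.
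- A Borel graph of bounded degree has a proper Borel colouring with finitely many colours.

The next lemma is due to Gaboriau [G1].

**Lemma 2.1.**

(a) *If $\Lambda_0,\Lambda_1,\dots$ generate $\Lambda$ and each $\Lambda_0\cap\Lambda_n$ is infinite, then $\delta(\Lambda)\le\sum_n\delta(\Lambda_n)$.*

(b) *If $\Lambda\le\Lambda'$ and $\Lambda\cap g\Lambda g^{-1}$ is infinite for all $g\in\Lambda'$, then $\delta(\Lambda')\le\delta(\Lambda)$.*

*Proof.* (a) For $n\ge1$ choose complete sections $Y_n$ of $R_{\Lambda_0\cap\Lambda_n}$ with $\sum\mu(Y_n)<\varepsilon$. Then $R_{\Lambda_0}$ and the relations $R_{\Lambda_n}|_{Y_n}$ generate $R_\Lambda$. The latter have costs $\delta(\Lambda_n)+\mu(Y_n)$.

(b) Choose complete sections $Y_g$ of $R_{\Lambda\cap g\Lambda g^{-1}}$ with $\sum_g\mu(Y_g)<\varepsilon$. Since $(yh)g=(yg)(g^{-1}hg)$, the relation $R_\Lambda$ and the maps $g|_{Y_g}$ generate $R_{\Lambda'}$. ∎

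## 3. The inequality

**Lemma 3.1.** *Let $\Lambda\le\Gamma$ be finitely generated. Let $Q,T_1,\dots,T_r\subseteq\Gamma$ be finite, where $e\in Q$ and $r\ge0$, and let $w_1,\dots,w_r\ge0$. For nonempty finite $C\subseteq\Gamma$ put*
$$f(C)=|CQ\Lambda/\Lambda|-1+\sum_kw_k|CT_k|.$$
*Then for every nonempty finite $A$ there is a finitely generated subgroup $\Lambda'\supseteq\Lambda\cup Q$ with*
$$\delta(\Lambda')+\sum_kw_k|\Lambda'\backslash\Lambda'T_k|\ \le\ \delta(\Lambda)+\frac{f(A)}{|A|}.$$

*Proof.* Replace $A$ by a nonempty subset minimizing $f(C)/|C|$, and call the minimum $\lambda$. Then
$$f(A)=\lambda|A|,\qquad f(C)\ge\lambda|C|\quad\text{for all nonempty }C\subseteq A. \tag{4}$$
Put $\Lambda'=\langle\Lambda,Q,A^{-1}A\rangle$.

*Construction.* Let $D=A\cup\bigcup_kAT_k$. Colour the graph joining $x$ to $xg$ for $g\in DD^{-1}\setminus\{e\}$. This gives a Borel partition $\Omega=\Omega_1\sqcup\dots\sqcup\Omega_N$ such that, for each $n$, the sets $xD$ with $x\in\Omega_n$ are pairwise disjoint.

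For $0\le n\le N$ let $V_n=(\Omega_1\cup\dots\cup\Omega_n)A$. Let $E_n$ be the smallest equivalence relation that contains $R_\Lambda$ and in which each set $xAQ$, for $x\in\Omega_1\cup\dots\cup\Omega_n$, lies in one class. Then
$$V_0=\varnothing,\quad E_0=R_\Lambda,\qquad V_N=\Omega,\quad E_N=R_{\Lambda'}.$$
Since $e\in Q$,
$$z\in V_n\ \Longrightarrow\ zQ\Lambda\text{ lies in the }E_n\text{-class of }z. \tag{5}$$

Let $c_{n,k}(y)$ be the number of $E_n$-classes meeting $yT_k^{-1}\cap V_n$. Define the potential
$$\Psi_n=\operatorname{Cost}(E_n)+\sum_kw_k\int c_{n,k}\,d\mu.$$
We have $\Psi_0=1+\delta(\Lambda)$ and, by freeness,
$$\Psi_N=1+\delta(\Lambda')+\sum_kw_k|\Lambda'\backslash\Lambda'T_k|.$$
It therefore suffices to prove
$$\Psi_{n+1}-\Psi_n\le\lambda\,\mu(V_{n+1}\setminus V_n). \tag{6}$$

Fix $n<N$. For $x\in\Omega_{n+1}$, partition $\{a\in A:xa\in V_n\}$ according to the $E_n$-class of $xa$. Let $\mathcal P(x)$ be the resulting family of nonempty sets. The family itself may be empty.

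*Change in cost.* The $E_n$-class of $xg$ depends only on $g\Lambda$. By (5), for $C\in\mathcal P(x)$ all cosets in $CQ\Lambda/\Lambda$ give the same class, and different $C$ give different classes. In particular these sets of cosets are disjoint. Hence the number of $E_n$-classes meeting $xAQ$ is at most
$$|AQ\Lambda/\Lambda|-\sum_{C\in\mathcal P(x)}\big(|CQ\Lambda/\Lambda|-1\big).$$
These classes can be joined by edges between points of $xAQ$, using one edge fewer than there are classes. The choice of edges need depend only on the partition of the finite set $AQ$ induced by $E_n$, so it is Borel in $x$. Together with $E_n$, these edges generate $E_{n+1}$. Thus
$$\operatorname{Cost}(E_{n+1})-\operatorname{Cost}(E_n)\le\int_{\Omega_{n+1}}\Big[|AQ\Lambda/\Lambda|-1-\sum_{C\in\mathcal P(x)}\big(|CQ\Lambda/\Lambda|-1\big)\Big]d\mu(x). \tag{7}$$

*Change in $c_{n,k}$.* If $y\notin\Omega_{n+1}AT_k$, then $yT_k^{-1}\cap V_{n+1}=yT_k^{-1}\cap V_n$, so $c_{n+1,k}(y)\le c_{n,k}(y)$.

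Otherwise $y=xg$ for unique $x\in\Omega_{n+1}$ and $g\in AT_k$, and
$$yT_k^{-1}\cap V_{n+1}\subseteq(yT_k^{-1}\cap V_n)\cup xA.$$
For each $C\in\mathcal P(x)$ with $g\in CT_k$, the set $yT_k^{-1}\cap V_n$ meets $xC$. The corresponding $E_n$-classes are distinct, and they all lie in the $E_{n+1}$-class containing $xA$. Therefore
$$c_{n+1,k}(xg)-c_{n,k}(xg)\le1-\#\{C\in\mathcal P(x):g\in CT_k\}.$$
Sum over $g\in AT_k$ and use invariance of $\mu$:
$$\int(c_{n+1,k}-c_{n,k})\,d\mu\le\int_{\Omega_{n+1}}\Big[|AT_k|-\sum_{C\in\mathcal P(x)}|CT_k|\Big]d\mu(x). \tag{8}$$

*Conclusion.* By (7), (8) and then (4),
$$\Psi_{n+1}-\Psi_n\le\int_{\Omega_{n+1}}\Big[f(A)-\sum_{C\in\mathcal P(x)}f(C)\Big]d\mu(x)\le\lambda\int_{\Omega_{n+1}}|xA\setminus V_n|\,d\mu(x).$$
The sets $xA$ with $x\in\Omega_{n+1}$ are disjoint, so the last integral equals $\mu(V_{n+1}\setminus V_n)$. This proves (6). ∎

**Proof of Theorem C.** For $i<k$ put $T_{ik}=S_{ik}A_k^{-1}$. Set
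$$\eta_j=\sum_{k>j}\frac{|A_jT_{jk}|}{|A_j||A_k|}-\frac1{|A_j|}.$$
Let $\Lambda_0=\{e\}$, $Q_1=\{e\}$, and $Q_j=\bigcup_{i<j}S_{ij}^{-1}$ for $j\ge2$. By hypothesis $e\in Q_j$.

For $j=1,\dots,m$, apply Lemma 3.1 to $\Lambda_{j-1}$, $Q_j$ and $A_j$, using the sets $T_{jk}$ with weights $1/|A_k|$ for $k>j$. We obtain a finitely generated $\Lambda_j\supseteq\Lambda_{j-1}\cup Q_j$ with
$$\delta(\Lambda_j)+\sum_{k>j}\frac{|\Lambda_j\backslash\Lambda_jT_{jk}|}{|A_k|}\le\delta(\Lambda_{j-1})+\frac{|A_jQ_j\Lambda_{j-1}/\Lambda_{j-1}|}{|A_j|}+\eta_j. \tag{9}$$
Define
$$P_j=\delta(\Lambda_j)+\sum_{i\le j<k}\frac{|\Lambda_j\backslash\Lambda_jT_{ik}|}{|A_k|}.$$
Since $\delta(\Lambda_0)=-1$, (9) gives $P_1\le\eta_1$. For $j\ge2$, taking inverses gives
$$|A_jQ_j\Lambda_{j-1}/\Lambda_{j-1}|\le\sum_{i<j}|\Lambda_{j-1}\backslash\Lambda_{j-1}T_{ij}|.$$
Also, the coset counts for $T_{ik}$ with $i<j<k$ do not increase when $\Lambda_{j-1}$ is enlarged to $\Lambda_j$. So (9) gives $P_j\le P_{j-1}+\eta_j$. Hence $\delta(\Lambda_m)=P_m\le\sum_j\eta_j$, and $\Lambda_m$ contains every $S_{ij}$. ∎

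**Proof of Theorem B.** Take $m=2$, $A_1=A$, $A_2=B^{-1}$ and $S_{12}=S$. Then $\Lambda=\Gamma$. ∎

If $0<\kappa\le\delta(\Gamma)$, then (3) implies
$$1+\kappa|ASB|\ge(1+\kappa|A|)(1+\kappa|B|). \tag{10}$$

**Cases of equality in (3).**

- Let $\Gamma$ be free on $\alpha_1,\dots,\alpha_r$, and take $S=\{e,\alpha_1,\dots,\alpha_r\}$, $A=S^p$, $B=S^q$. Equality follows from $|S^n|=1+r+\dots+r^n$.
- Let $\Gamma$ be finite, and take $A=B=\Gamma$.
- Let $\Gamma=A*_CB$ with $A,B$ finite groups, and take $S=A\cup B$. Then $|ASB|=|AB|=|A||B|/|C|$.

## 4. Proof of Theorem A

Let $\Gamma$ preserve an infinite $\sigma$-finite measure $\nu$ on a standard Borel space $X$. We first recall the two hypotheses from [BB].

*Partial double recurrence.* Let $\mathcal C\subseteq X^2$ be the infinitely conservative part of the diagonal action [BB, Appendix A]. It is symmetric up to null sets. For every measurable $W\subseteq X^2$, almost every point of $W\cap\mathcal C$ is returned to $W$ by infinitely many group elements.

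The action is *partially doubly recurrent* if almost every pair $(x,y)$ is joined by a finite chain whose consecutive pairs lie in $\mathcal C$. Since $\mathcal C$ is defined only up to null sets, this is understood to hold for every representative of $\mathcal C$. In particular $\mathcal C$ is not null, so $\Gamma$ is infinite.

*Limit-amenability.* The action is *limit-amenable* if it is weakly contained in the class of amenable measure preserving actions. For $0<\nu(U)<\infty$, put
$$\operatorname{Ret}_U(x)=\{g\in\Gamma:xg\in U\}.$$
Let $L_U$ be the law of this set in $\{0,1\}^\Gamma$ when $x$ has law $\nu|_U/\nu(U)$. We use only one consequence of limit-amenability, namely [BB, Theorem 3.1] applied to the indicator of $U$: each $L_U$ is a weak limit of laws $L_{U'}$ coming from amenable actions.

For a nonempty finite $A\subseteq\Gamma$, let $L_A$ be the law of $a^{-1}A$ with $a$ uniform in $A$. Say that a sequence $(A_n)$ *models* $U$ if $L_{A_n}\to L_U$ weakly. The next lemma is a form of [BB, Theorem 4.1].

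**Lemma 4.1.** *In a limit-amenable action of an infinite group, every set $U$ of finite positive measure has a model.*

*Proof.* It suffices to treat amenable actions. Taking the product with a Bernoulli shift does not change $L_U$. So we may assume that the action is free and that its orbit relation is an increasing union of finite relations $R_k$.

The sets $\{g:xg\in U,\ (x,xg)\in R_k\}$ increase to $\operatorname{Ret}_U(x)$. Since $R_k|_U$ preserves the measure, the law of each of these sets is a mixture of laws $L_A$. It remains to approximate a finite rational mixture $\sum_jq_jL_{A_j}$ by a single $L_A$.

Given a finite $K\subseteq\Gamma$, let $A$ be a disjoint union of $k_j$ left translates of each $A_j$, with $k_j|A_j|$ proportional to $q_j$. Place them so that, for $a$ in one translate, $aK$ meets no other. Then $L_A$ and the mixture have the same marginal on $K$. ∎

For $g\in\Gamma$ let $\mathcal C_g=\{(x,y):(x,yg^{-1})\in\mathcal C\}$, which is not null. Put
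$$\theta_g(U,V)=\frac{\nu^2((U\times V)\setminus\mathcal C_g)}{\nu(U)\nu(V)}.$$

**Lemma 4.2.** *If $(A_n)$ models $U$ and $(B_n)$ models $V$, then*
$$\limsup_n\frac{|A_ngB_n^{-1}|}{|A_n||B_n|}\le\theta_g(U,V).$$

*Proof.* The solutions of $a'gb'^{-1}=agb^{-1}$ are $(a',b')=(ah,\,bg^{-1}hg)$ with $h\in\Gamma$. Hence, for independent uniform $a\in A_n$ and $b\in B_n$,
$$\frac{|A_ngB_n^{-1}|}{|A_n||B_n|}=\mathbb E\,\frac1{|a^{-1}A_n\cap g(b^{-1}B_n)g^{-1}|}.$$
On pairs of sets containing $e$, the function $(P,P')\mapsto1/|P\cap gP'g^{-1}|$ is upper semicontinuous and at most $1$. So the limsup is at most the average over $U\times V$ of
$$\frac1{|\operatorname{Ret}_U(x)\cap g\operatorname{Ret}_V(y)g^{-1}|}.$$
The intersection is the set of $h$ with $(x,yg^{-1})h\in U\times Vg^{-1}$. It is infinite for almost every $(x,y)\in(U\times V)\cap\mathcal C_g$. ∎

**Proof of Theorem A.** Choose refining countable Borel partitions of $X$ into sets of finite measure that together generate the Borel sets. Let $U_n(x)$ be the cell of $x$ in the $n$th partition. We ignore the null set of points lying in some null cell. Write $x\to_gy$ if
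$$\theta_g(U_n(x),U_n(y))\to0\qquad(n\to\infty).$$
By martingale convergence, $x\to_gy$ for almost every $(x,y)\in\mathcal C_g$.

The relation $\to_e$ is symmetric and contains a representative of $\mathcal C$. By partial double recurrence and Fubini's theorem, some conull set $Y$ lies in one connected component of the graph $\to_e$.

Fix a nonempty finite $S\subseteq\Gamma$ and $\varepsilon>0$. For each $s\in S$ choose $x_s,y_s\in Y$ with $x_s\to_sy_s$. Choose a walk $z_1,\dots,z_m$ in the graph $\to_e$, with repetitions allowed, and indices $i(s)<j(s)$ such that $z_{i(s)}=x_s$ and $z_{j(s)}=y_s$ for all $s\in S$.

Let $S_{ij}$ consist of those $s$ with $(i(s),j(s))=(i,j)$, together with $e$ when $j=i+1$. Then $z_i\to_gz_j$ for every $g\in S_{ij}$. These data are finite and fixed, so for large $n$,
$$\sum_{i<j}\sum_{g\in S_{ij}}\theta_g(U_n(z_i),U_n(z_j))<\varepsilon.$$
By Lemmas 4.1 and 4.2, there are nonempty finite sets $A_1,\dots,A_m$ with
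$$\sum_{i<j}\frac{|A_iS_{ij}A_j^{-1}|}{|A_i||A_j|}<\varepsilon.$$
Theorem C now gives a subgroup $\Lambda\supseteq S$ with $\delta(\Lambda)<\varepsilon$.

If $\Gamma$ is locally finite, it is infinite and amenable, and we are done. Otherwise fix an infinite finitely generated subgroup $H$ and enumerate $\Gamma=\{g_0,g_1,\dots\}$. By what we have shown, there are subgroups $\Lambda_n\supseteq H\cup\{g_n\}$ with $\delta(\Lambda_n)<2^{-n}\varepsilon$. Lemma 2.1(a) gives $\delta(\Gamma)\le2\varepsilon$. Thus $\delta(\Gamma)=0$, and the free pmp action was arbitrary. ∎

## 5. Growth

We need a slight extension of Khezeli's theorem. Its proof also shows how that theorem follows from (10).

**Lemma 5.1.** *If $H,K\le\Gamma$ are infinite and commute elementwise, then $\delta(HK)=0$.*

*Proof.* For infinite subgroups $H_0\le H$ and $K_0\le K$, Lemma 2.1(b) gives
$$\delta(HK)\le\delta(H_0K)\le\delta(H_0K_0)\le\min(\delta(H_0),\delta(K_0)).$$
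So we are done if $H$ or $K$ has an infinite amenable subgroup. Otherwise we may assume that both are finitely generated, with growth rates $\omega_H,\omega_K>1$ for some word metrics. The abelian group $H\cap K$ is then finite. Put
$$B_r=\{hk:\ |h|\log\omega_H+|k|\log\omega_K\le r\}.$$
Then $B_rB_{r'}\subseteq B_{r+r'}$ and $|B_r|\le e^{r+o(r)}$.

Sphere sizes are submultiplicative, so the sphere of radius $i$ in $H$ has at least $\omega_H^i$ elements, and likewise in $K$. Each integer $0\le i\le r/\log\omega_H$ therefore contributes at least $e^r/\omega_K$ pairs $(h,k)$ with $|h|=i$. The map $(h,k)\mapsto hk$ is $|H\cap K|$-to-one, so $|B_r|e^{-r}\to\infty$.

Choose $c$ such that $B_c$ generates $HK$. If $\kappa=\delta(HK)>0$, then (10) gives
$$(1+\kappa|B_r|)^n\le1+\kappa|B_{n(r+c)}|.$$
Taking $n$th roots and letting $n\to\infty$ gives $\kappa|B_r|\le e^{r+c}$, a contradiction. ∎

**Proof of Corollary E.** Put $b_n=1+\kappa|S^{n-1}|$. By (10), $b_{p+q}\ge b_pb_q$. Part 1 is the inequality $b_{2k}\ge b_2^k$. Also $b_n\le\lim_kb_{nk}^{1/k}=\omega^n$, which is the upper bound in part 2 and shows that $\omega>1$. The lower bound follows from submultiplicativity of $|S^n|$.

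For part 3, we first show that some finite $W\subseteq N$ has finite centralizer in $\Gamma$. By Lemma 2.1(b), $N$ is not amenable, so it contains an infinite finitely generated subgroup $H$. Let $K$ be the centralizer of $H$ in $\Gamma$. If no such $W$ exists, then $K\cap gKg^{-1}$ is infinite for every $g$, since it is the centralizer of the finitely generated group $\langle H,gHg^{-1}\rangle\le N$. Lemmas 2.1(b) and 5.1 then give $\delta(\Gamma)\le\delta(HK)=0$, a contradiction.

Let $Z$ be the finite centralizer of $W$, and choose $\ell$ with $W\subseteq S^\ell$. Suppose that $\Gamma/N$ has growth rate $\omega$. Then it has at least $\omega^n$ elements of length exactly $n$. For each of them choose a geodesic word, and let $g_0,\dots,g_n\in\Gamma$ be its prefixes, which are distinct.

The tuples $(g_iwg_i^{-1})_{w\in W}$ take at least $(n+1)/|Z|$ values. So for some $w\in W$, the elements $g_iwg_i^{-1}g_n$ take at least $((n+1)/|Z|)^{1/|W|}$ values. All of them lie in $g_nN\cap S^{n+\ell}$. Hence
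$$|S^{n+\ell}|\ge\omega^n\big((n+1)/|Z|\big)^{1/|W|},$$
which contradicts part 2 for large $n$. ∎

**Proof of Corollary F.** We may take the free group to be countable. Pick $u\in U$ and put $S=Uu^{-1}\ni e$.

If $\langle S\rangle$ is not cyclic, then every finitely generated subgroup containing $S$ is free of rank at least two, so has $\delta\ge1$. Apply Theorem C with $A_1=U$, $S_{12}=S$ and $A_2=(uU)^{-1}$. This gives $|U^3|\ge|U|^2+2|U|$.

Otherwise $U\subseteq\langle c\rangle u$, where $\langle c\rangle$ is a maximal cyclic subgroup and $u\notin\langle c\rangle$. Then $c$ and $u$ do not commute, so they freely generate a free group. Hence $|U^3|=|U|^3\ge|U|^2+2|U|$, since $|U|\ge2$.

For optimality, take $U=\{\alpha,\dots,\alpha^n,\beta\}$ with $\alpha,\beta$ free generators. Then $|U^3|=n^2+O(n)$. ∎

## 6. Proof of Proposition D

Let $\Theta$ be the graph with two vertices joined by three edges. Put a copy of $\mathbb Z^3$ at each vertex, and let the $i$th edge identify the $i$th coordinate axes. The fundamental group of this graph of groups is
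$$\Gamma=\big\langle x_i,y_i,t_i\ (i=1,2,3)\ \big|\ [x_i,x_j]=[y_i,y_j]=e,\ \ x_it_i=t_iy_i,\ \ t_1=e\big\rangle.$$
That $\Gamma$ has fixed price one already follows from [G1]. We use it only to compare the criteria.

Let $A$ and $B$ be the boxes $\{0,\dots,n-1\}^3$ in the two vertex groups. For each of the nine listed generators $s$ we have $|AsB|\le2n^5$, while $|A||B|=n^6$. This proves the first assertion.

Now let $S$ be any finite generating set. We show that (1) fails, by a periodicity argument in the spirit of [R, Sa]. In this section $\Gamma$ acts on the left on its Bass–Serre tree, with quotient $\Theta$.

**Step 1: two axes.** Let $\rho:\Gamma\to\pi_1(\Theta)\cong F_2$ be the quotient map killing the vertex groups. Choose $s,t\in S$ whose images do not commute. Both are hyperbolic, with axes $L_s$ and $L_t$.

For a vertex $m\in L_s$, the segment $[m,sm]$ projects to a homotopically nontrivial loop in $\Theta$. It therefore contains two consecutive edges lying over different edges of $\Theta$. Their stabilizers are different coordinate axes of a vertex group. So $[m,sm]$ has trivial pointwise stabilizer, and the same holds for $t$.

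If $L_s\cap L_t$ contained a ray, the commutator of $s$ and $t$ would fix a subray and so be trivial. Thus the projections $I_s$ of $L_t$ to $L_s$, and $I_t$ of $L_s$ to $L_t$, have finitely many vertices. Every vertex of the tree projects into $I_s$ on $L_s$ or into $I_t$ on $L_t$.

Fix a vertex $o$, and let $F\subseteq\Gamma$ be finite and nonempty. After possibly exchanging $s$ and $t$, there are a vertex $m\in L_s$ and a set $F_0\subseteq F$ such that $a^{-1}o$ projects to $m$ for every $a\in F_0$, and
$$n:=|F_0|\ge\frac{|F|}{|I_s|+|I_t|}.$$
It suffices to prove $|F_0sF_0^{-1}|>n^2/10$. Suppose this is false.

**Step 2: a forest.** For $a,b\in F_0$, the geodesic from $o$ to $asb^{-1}o$ passes through $am$ and then $asm$. The vertices $asm$, for $a\in F_0$, are distinct. Indeed, $asm=a'sm$ forces $am=a'm$, so that $a^{-1}a'$ fixes $[m,sm]$.

Write $a\prec a'$ if $a\ne a'$ and $asm\in[o,a'sm]$. This makes $F_0$ a rooted forest. Call a pair $(a,b)$ *terminal* if no $a'\succ a$ has $a'sm\in[o,asb^{-1}o]$. A terminal pair is determined by its product $asb^{-1}$, so there are at most $n^2/10$ terminal pairs.

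If $a$ is a leaf, then every pair $(a,b)$ is terminal. So there are at most $n/10$ leaves, and hence at most $n/10$ elements with two or more children. At most $3n/10$ elements $a$ lie in more than $n/3$ terminal pairs $(a,b)$. Thus there is a set $G$ of at least $n/2$ elements $a$, each having a unique child $a^+$, such that
$$v(a):=s^{-1}a^{-1}a^+sm\ \in\ [m,b^{-1}o]$$
for at least $2n/3$ elements $b\in F_0$.

**Step 3: a contradiction.** Call a vertex *heavy* if it lies on $[m,b^{-1}o]$ for at least $2n/3$ elements $b\in F_0$. Any two heavy vertices lie on a common geodesic from $m$, so the heavy vertices form a segment $[m,w]$. The map $a\mapsto a^+$ is injective on $G$, and $1/2+2/3>1$. So some $a\in G$ satisfies $w\in[m,(a^+)^{-1}o]$.

For this $a$, the heavy vertex $v(a)$ lies on $[m,(a^+)^{-1}o]$. So does $(a^+)^{-1}am$, because $am\in[o,a^+m]$. Their distances from $m$ are $d(asm,a^+sm)$ and $d(am,a^+m)$, which are equal and positive. Hence
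$$v(a)=(a^+)^{-1}am. \tag{11}$$

Let $\sigma,\alpha,\beta$ be the edge paths in $\Theta$ obtained by projecting $[m,sm]$, $[am,a^+m]$ and $[asm,a^+sm]$, without cancellation. Denote reversal by a bar. Projecting $[am,a^+sm]$ gives $\alpha\sigma=\sigma\beta$, and (11) gives $\beta=\bar\alpha$.

So $\alpha\sigma=\sigma\bar\alpha$, and reversing gives $\alpha\bar\sigma=\bar\sigma\bar\alpha$. Iterating these identities shows that both $\sigma$ and $\bar\sigma$ are initial segments of $\alpha^j$ for large $j$. They have the same length, so $\sigma=\bar\sigma$. This is impossible for a nontrivial loop, because $\pi_1(\Theta)$ is torsion-free. ∎
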